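\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,a4}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\PC}{\mathrm{PC}}
\newcommand{\proj}{\mathbf{Proj}}
\newcommand{\aff}{\mathbf{Aff}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}

\begin{document}

\title{Zimmer's conjecture and higher-dimensional piecewise groups}
\author{Claude}
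\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Zimmer's conjecture for piecewise linear actions of lattices in split simple Lie groups of higher rank. For a lattice in $\SL_n(\R)$, $n\ge 3$, the least dimension of a compact manifold with an infinite piecewise linear action is exactly $n$. The results hold for discontinuous transformations, and have piecewise projective versions. We also show that no lattice in a simple linear Lie group of higher rank embeds in a Brin--Thompson group. The main tool is an index for commensurated $\sigma$-algebras.
\end{abstract}
\maketitle

\section{Introduction}

Cornulier \cite{C1,C2} proved that a Kazhdan group of piecewise projective transformations of the projective line is finite. This paper is about the corresponding problem in arbitrary dimension. We first describe the groups of transformations, and then the kind of rigidity that can be expected from them.

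\subsection{Piecewise groups}

Let $M\subset\R^d$ be a finite union of $d$-simplices. Consider the bijections between dense open subsets of $M$ whose domain is a finite disjoint union of open convex polytopes, on each of which the bijection is a projective transformation. Identify two of them if they agree on a dense open subset. The result is a group $\PC_\proj(M)$. Requiring the pieces to be affine defines a subgroup $\PC_\aff(M)$. These groups contain several familiar ones.
\begin{itemize}
\item The group of piecewise linear (PL) homeomorphisms of a compact PL $d$-manifold embeds in some $\PC_\aff(M)$: triangulate the manifold and place its $d$-simplices disjointly in $\R^d$.
\item In the same way, the piecewise projective transformations of $\mathbf{P}^d(\R)$ form a group $\PC_\proj(M)$. For $d=1$ this is the group of \cite{C1}.
\item The elements of $\PC_\aff([0,1]^d)$ with diagonal linear parts form a subgroup. It contains the Brin--Thompson group $dV$ \cite{Bri} and all exchanges of polytopes by translations.
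\end{itemize}

\subsection{Rigidity properties: Kazhdan and Zimmer}

In dimension 1, a transformation has finitely many singular points. This produces a commensurated set, to which Property~FW, and hence Property~T, can be applied \cite{C1,LMT}. In higher dimension the singular sets are infinite, and Property~T is no longer an obstruction: Sauer and Schesler \cite{SS} showed that $dV$ itself has Property~T for large $d$.

So we consider the original examples of Kazhdan groups. Throughout the paper, $G$ is a connected simple linear Lie group of real rank $\ge 2$, with Lie algebra $\g$, and $\Gamma$ is a lattice in $G$, cocompact or not. Two integers are attached to $G$:
\begin{itemize}
\item $n(G)$ is the least dimension of a nontrivial complex representation of $\g$;
\item $r(G)$ is the least number of restricted roots, counted up to positive proportionality, lying outside a proper parabolic subgroup.
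\end{itemize}
If $G$ is split, then $r(G)$ is the least dimension of a flag manifold of $G$. It equals $n-1$ for $\SL_n(\R)$ and for $\Sp_n(\R)\subset\SL_n(\R)$, and $57$ for the split form of $E_8$.

For split $G$, Zimmer's conjecture predicts that an action of $\Gamma$ on a compact $d$-manifold has finite image if $d<r(G)$, and is isometric if it preserves a volume and $d<n(G)$; see \cite[Conjecture 1.2]{BFH1}. For $C^2$-actions, finiteness below $r(G)$ is a theorem of Brown, Fisher and Hurtado \cite{BFH1,BFH2}. Brown, Damjanovi\'c and Zhang \cite{BDZ} treated $C^1$-actions in dimension below the rank.

Much less is known without differentiability. The case of the circle is due to Deroin and Hurtado \cite{DH}. In higher dimension, results such as \cite{BV} use torsion in $\Gamma$, and do not pass to finite index subgroups. The PL case was studied by Ye \cite{Ye}. He obtained finiteness on surfaces other than the torus and the Klein bottle, for a class of lattices including the finite index subgroups of $\SL_n(\Z)$, $n\ge 5$, together with partial results in dimension~3.

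\subsection{Results}

For the special linear and symplectic groups we find the exact thresholds.

\begin{thm}\label{t_sl}
Let $\Gamma$ be a lattice in $\SL_n(\R)$, $n\ge 3$, or in $\Sp_n(\R)$, $n\ge 4$ even.
\begin{enumerate}
\item\label{sl1} If $d<n-1$, every homomorphism $\Gamma\to\PC_\proj(M)$ has finite image.
\item\label{sl2} If $d<n$, every homomorphism $\Gamma\to\PC_\aff(M)$ has finite image.
\end{enumerate}
\end{thm}

Both bounds are optimal for every such $\Gamma$. Indeed, $\Gamma$ acts projectively on $\mathbf{P}^{n-1}(\R)$, and affinely on the Hopf manifold $(\R^n\smallsetminus\{0\})/(v\sim 2v)$.

\begin{cor}
For $\Gamma$ as in Theorem \ref{t_sl}, the least dimension of a compact PL manifold on which $\Gamma$ acts by PL homeomorphisms with infinite image is $n$.\qed
\end{cor}

This is one more than in the smooth category. For general $G$ we have the following.

\begin{thm}\label{t_gen}
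A homomorphism $\rho:\Gamma\to\PC_\proj(M)$ has finite image in each of the following cases:
\begin{enumerate}
\item\label{g1} $d<r(G)$;
\item\label{g2} $d<n(G)$, and $\rho(\Gamma)$ consists of volume-preserving piecewise affine maps;
\item\label{g3} $d$ is arbitrary, and $\rho(\Gamma)$ consists of piecewise affine maps with diagonal linear parts.
\end{enumerate}
\end{thm}

By a PL volume we mean a measure with constant positive density on each top-dimensional simplex of some triangulation.

\begin{cor}[Zimmer's conjecture for PL actions]
Suppose that $G$ is split, and let $\Gamma$ act by PL homeomorphisms on a compact PL $d$-manifold. If $d$ is less than the dimension of every flag manifold of $G$, or if the action preserves a PL volume and $d<n(G)$, then the action has finite image.\qed
\end{cor}

\begin{cor}
Every homomorphism from $\Gamma$ to a Brin--Thompson group $dV$ has finite image. In particular, $\SL_3(\Z)$ embeds in none of these groups.\qed
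\end{cor}

The proofs begin with a specialization argument, which makes all coefficients algebraic. Then $\Gamma$ acts on a compact space of ultrafilters, and invariant measures on this space are dealt with by known superrigidity theorems. This is enough for Theorem \ref{t_gen}(\ref{g2}).

The main case is the one without invariant measure. A theorem of Nevo and Zimmer \cite{NZ} then provides an equivariant map to a flag manifold of $G$. As Brown, Rodriguez Hertz and Wang \cite{BRW} do for smooth actions, we compare the roots of $G$ with Lyapunov exponents. Their tool is Ledrappier--Young theory, which is not available here, since we have no control on how the measures accumulate on the singularities.

We use instead that a piecewise action commensurates the $\sigma$-algebras generated by Oseledets subspaces, and therefore shifts them by an index, as it would a commensurated set. The index is the integral of an information cocycle in the sense of \cite{BS}, and is related to the entropies of \cite{FH,LL}. It satisfies a monotonicity property (Lemma \ref{l_mon}) in which the shape of the pieces plays no role. Theorems \ref{t_sl}(\ref{sl2}) and \ref{t_gen}(\ref{g3}) also need a commutator argument, which is inspired by the high entropy method of Einsiedler and Katok \cite{EK}.

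\section{Main concepts and auxiliary proofs}

Since $\Gamma$ is residually finite, we may pass to a finite index subgroup and assume that $G$ has trivial center. Fix an Iwasawa subgroup $AN$, and the minimal parabolic subgroup $P$ containing it. Roots and Lyapunov weights are viewed as homomorphisms $A\to\R$. For a root $\beta$, put $U_\beta=\exp(\g_\beta\oplus\g_{2\beta})$; put $U_{2\beta}=\{1\}$ if $2\beta$ is not a root.

We begin with the index. Let $(Y,\lambda)$ be a standard probability space. Its $\sigma$-algebras are taken modulo null sets, and are identified with measurable partitions. For a countable partition $\PP$ and a $\sigma$-algebra $\F$, let $I(\PP|\F)$ be the conditional information function. It is finite almost everywhere, and its integral is the conditional entropy $\Ent(\PP|\F)$.

\begin{defn}
Two $\sigma$-algebras $\F,\F'$ are commensurate if $\F\vee\PP=\F'\vee\PP$ for some countable partition $\PP$. In this case, define the function
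\[[\F:\F']=I(\PP|\F')-I(\PP|\F).\]
Let $a$ be an automorphism of $(Y,\lambda)$. If $\F$ is commensurate to $a^{-1}\F$ and $[\F:a^{-1}\F]$ is integrable, the index of $a$ on $\F$ is $\tau_a(\F)=\int[\F:a^{-1}\F]\,d\lambda$.
\end{defn}

By the chain rule for information, $[\F:\F']$ is unchanged when $\PP$ is refined. So it does not depend on $\PP$, and $[\F:\F'']=[\F:\F']+[\F':\F'']$.

\begin{lem}\label{l_ind}
The following hold whenever the indices are defined.
\begin{enumerate}
\item $\tau_{ab}(\F)=\tau_a(\F)+\tau_b(\F)$.
\item If $\F$ and $\F'$ are commensurate, then $\tau_a(\F)=\tau_a(\F')$.
\item If an automorphism $u$ commutes with $a$, then $\tau_a(u^{-1}\F)=\tau_a(\F)$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $[u^{-1}\F:u^{-1}\F']=[\F:\F']\circ u$ for every automorphism $u$. This gives (3) and, by additivity, (1). In (2), the two integrands differ by $h-h\circ a$, where $h=[\F:\F']$. An integrable coboundary of a measurable function has integral zero.
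\end{proof}

Here is the space $Y$ that we use. Let $X'$ be a nonempty compact metrizable $\Gamma$-space {\it without invariant probability measure}. Let $V$ be a finite-dimensional real vector space, $\Lambda\subset\GL(V)$ a finitely generated subgroup, and $c:\Gamma\times X'\to\Lambda$ a locally constant cocycle.

Let $\mathcal D$ be a Borel fundamental domain for $G/\Gamma$. For $g\in G$ and $w\in\mathcal D$, let $\gamma=\gamma(g,w)$ be the element of $\Gamma$ such that $gw\gamma^{-1}\in\mathcal D$. Then $G$ acts on $Y=\mathcal D\times X'$ by $g(w,x)=(gw\gamma^{-1},\gamma x)$. For $y=(w,x)$, we write
\[c(g,y)=c(\gamma,x),\qquad \kappa_g(y)=(\gamma,c(\gamma,x))\in\Gamma\times\Lambda.\]
We choose $\mathcal D$ so that the word length of $\gamma(g,\cdot)$ is integrable for each $g$ \cite[\S 2]{Sha}. For a probability measure on $Y$ projecting to the Haar measure on $\mathcal D$, the map $\kappa_g$ then has integrable word length, and hence finite entropy.

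\begin{prop}\label{p_nz}
There are a maximal proper parabolic subgroup $Q\supset P$ and an $AN$-invariant, $A$-ergodic probability measure $\lambda$ on $Y$, projecting to the Haar measure, such that the coset $Qw$ is almost surely a function of $x$.
\end{prop}
\begin{proof}
The group $P$ is amenable and is ergodic on $G/\Gamma$, so the Haar measure lifts to a $P$-invariant ergodic probability measure $\lambda_0$ on $Y$. Let $\nu$ be its average under a maximal compact subgroup. Then $\nu$ is $G$-ergodic, and is stationary under any admissible measure on $G$ that is bi-invariant under this subgroup. It is not $G$-invariant, because $X'$ has no invariant probability measure.

By Nevo and Zimmer \cite[Theorem 1]{NZ}, an ergodic stationary $G$-space whose measure is not invariant has an equivariant measurable map $\pi$ to some $G/Q$, with $P\subset Q\neq G$. We can take $Q$ maximal, and $\pi$ equivariant everywhere on an invariant conull Borel set \cite[B.5]{Zim}. This set is also $\lambda_0$-conull. The measure $\pi_*\lambda_0$ is $P$-invariant, hence is the Dirac mass at the base point. So $\pi(w^{-1}(w,x))=w^{-1}Q$ almost surely, and the left-hand side depends only on $x$.

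Let $\lambda$ be a typical $AN$-ergodic component of $\lambda_0$. It projects to the Haar measure by Moore's ergodicity theorem, and it is $A$-ergodic by Mautner's lemma.
\end{proof}

We fix $\lambda$ and $Q$. The multiplicative ergodic theorem for $A$ (see \cite{BRW}) gives an equivariant splitting $V=\bigoplus_\chi V_\chi(y)$, indexed by finitely many weights $\chi:A\to\R$, such that $c(a^n,y)$ has exponent $\chi(a)$ on $V_\chi(y)$. We denote this splitting by $s(y)$. Every measurable $A$-equivariant field of subspaces is the sum of its intersections with the $V_\chi$. Say that $u\in N$ {\it preserves the splitting} if $s(uy)=c(u,y)s(y)$ almost everywhere. Such elements form a subgroup.

\begin{lem}\label{l_tri}
If $\alpha$ is a positive root and $u\in U_\alpha$, then almost everywhere
\[c(u,y)V_\chi(y)\subset\bigoplus_{t\ge 0}V_{\chi+t\alpha}(uy).\]
\end{lem}
\begin{proof}
Let $\alpha(a)<0$. Since $a^nua^{-n}\to 1$, the first factor on the right of
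\[c(a^n,uy)\,c(u,y)=c(a^nua^{-n},a^ny)\,c(a^n,y)\]
is bounded in probability. So if $c(u,y)V_\chi(y)$ has a nonzero component in $V_{\chi'}(uy)$ with positive probability, then $\chi'(a)\le\chi(a)$. As this holds for all such $a$, we get $\chi'-\chi\in\R_{\ge 0}\alpha$.
\end{proof}

Let $B$ denote either $A$ or the kernel of a root.

\begin{defn}
A $B$-variable is a measurable map $f$ from $Y$ to a standard Borel space with an action of $B\times\Gamma\times\Lambda$, such that $f(ay)=(a,\kappa_a(y))f(y)$ almost everywhere, for each $a\in B$.
\end{defn}

For instance $x$ and $s$ are $A$-variables. So is $w$, for the action $(a,\gamma)w=aw\gamma^{-1}$ on $G$. If a closed subgroup $R$ is normalized by $B$, the coset $Rw$ is a $B$-variable. A tuple of variables is a variable.

The pairs $(f,\kappa_a)$ and $(f\circ a,\kappa_a)$ generate the same $\sigma$-algebra. Hence the index of $a$ on the $\sigma$-algebra generated by $f$ is defined, and equals
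\begin{equation}\label{e_tau}
\tau_a(f)=\Ent(\kappa_a|f\circ a)-\Ent(\kappa_a|f).
\end{equation}
We put $\tau_a(f|f')=\tau_a(f,f')-\tau_a(f')$. By Lemma \ref{l_ind}(2), this vanishes if $f$ takes countably many values.

\begin{defn}\label{d_exp}
Let $f,f'$ be $B$-variables. Suppose that $f$ takes values in a compact manifold on which $B\times\Gamma\times\Lambda$ acts smoothly. Suppose also given an equivariant family of embedded submanifolds $\Sigma(y)\ni f(y)$, where $\Sigma(y)$ depends only on $f'(y)$. The exponents of $a\in B$ on $f$ over $f'$ are the Lyapunov exponents of the derivative cocycle on the spaces $T_{f(y)}\Sigma(y)$.
\end{defn}

When $B=A$ these exponents are given by linear forms on $A$, called the weights of $f$ over $f'$. The same submanifolds can be used over any variable that determines $f'$. Two examples will occur constantly.
\begin{itemize}
\item For $a\in A$, let $\xi_a$ be the flag formed by the subspaces $\bigoplus_{\chi(a)\le t}V_\chi$. Take for $\Sigma$ the whole flag manifold. The weights of $\xi_a$ are the $\chi'-\chi$ with $\chi'(a)>\chi(a)$. They are positive on a neighborhood of $a$.
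\item Let $R'\subset R$ be connected unipotent subgroups of $G$ normalized by $B$. By Chevalley's theorem, $R'\backslash G$ embeds $(B\times G)$-equivariantly as a submanifold of a projective space. Take $\Sigma=R'\backslash Rw$. The exponents of $a$ on $R'w$ over $Rw$ are those of $\Ad(a)$ on the quotient $\rr/\rr'$ of Lie algebras.
\end{itemize}

\begin{lem}[Monotonicity]\label{l_mon}
Suppose that the exponents of $a$ on $f$ over $f'$ are $\ge 0$. Then for every $B$-variable $f''$,
\[0\le\tau_a(f|f',f'')\le\tau_a(f|f').\]
\end{lem}
\begin{proof}
Embed the compact manifold in some $\R^q$, and let $f_k$ be the dyadic cube of side $2^{-k}$ containing $f$. Put $b=a^n$ and $\kappa=\kappa_b$. The symmetry of mutual information gives
\begin{align*}
\Ent(\kappa|f_k,f')-\Ent(\kappa|f')&=\Ent(f_k|\kappa,f')-\Ent(f_k|f'),\\
\Ent(\kappa|f_k\circ b,f'\circ b)-\Ent(\kappa|f'\circ b)&=\Ent(f_k\circ b|\kappa,f')-\Ent(f_k|f').
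\end{align*}
In the second line we used that $b$ preserves $\lambda$, and that $(\kappa,f'\circ b)$ and $(\kappa,f')$ determine each other. Subtract and let $k\to\infty$. By (\ref{e_tau}) and martingale convergence,
\begin{equation}\label{e_lim}
n\,\tau_a(f|f')=\lim_{k\to\infty}\Big(\Ent(f_k\circ b|f_k,\kappa,f')-\Ent(f_k|f_k\circ b,\kappa,f')\Big).
\end{equation}

We claim that $\limsup_k\Ent(f_k|f_k\circ b,\kappa,f')=o(n)$. Let $\phi_y$ be the diffeomorphism $(b,\kappa(y))^{-1}$, and let $\ell_n(y)$ be the norm of its derivative on $T_{f(by)}\Sigma(by)$. The conditioning determines the set $\phi_y(\Sigma(by)\cap f_k(by))$, and this set contains $f(y)$. So the entropy is at most the integral of $\log N_k$, where $N_k(y)$ is the number of dyadic cubes of side $2^{-k}$ meeting this set. For a constant $C$ depending only on $q$, we have
\[N_k(y)\le C(1+\mathrm{Lip}(\phi_y))^q,\qquad \limsup_k N_k(y)\le C(1+\ell_n(y))^q,\]
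the second bound holding because $\Sigma(by)$ is embedded. The logarithm of the first bound is integrable. By Fatou's lemma, the upper limit of the entropy is at most $\log C+q\int\log(1+\ell_n)\,d\lambda$. This is $o(n)$ by the assumption on exponents and the subadditive ergodic theorem, and the claim is proved.

Now replace $f'$ by $(f',f'')$ in (\ref{e_lim}). Both entropies remain nonnegative and neither increases. Hence $-o(n)\le n\,\tau_a(f|f',f'')\le n\,\tau_a(f|f')+o(n)$.
\end{proof}

\begin{cor}[Independence]\label{c_indep}
Let $f_1,f_2,f'$ be $A$-variables. Suppose that, on some nonempty open subset of $A$, the weights of $f_1$ over $f'$ are $\ge 0$ and those of $f_2$ over $f'$ are $\le 0$. Then $\tau_a(f_2|f',f_1)=\tau_a(f_2|f')$ for all $a\in A$.
\end{cor}
\begin{proof}
We have $\tau_a(f_1|f')-\tau_a(f_1|f',f_2)=\tau_a(f_2|f')-\tau_a(f_2|f',f_1)$. On the open subset, Lemma \ref{l_mon} applied to $a$ and to $a^{-1}$ shows that the left side is $\ge 0$ and the right side is $\le 0$. A homomorphism on $A$ that vanishes on a nonempty open subset is zero.
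\end{proof}

For a connected unipotent subgroup $R$ normalized by $B$, an element $a\in B$ and a $B$-variable $f$, define the {\it defect}
\[D_a(R;f)=\tau_a(w|Rw)-\tau_a(w|Rw,f).\]
It measures how much $f$ reveals about the position of $w$ in its $R$-orbit. Also put $J_a(R)=\log\det(\Ad(a)|_{\rr})$. Say that $a$ expands (resp.\ contracts) $R$ if all eigenvalues of $\Ad(a)$ on $\rr$ are $>1$ (resp.\ $<1$).

\begin{lem}\label{l_def}
Suppose that $a$ expands $R$, and write $D(\cdot)=D_a(\cdot\,;f)$. Let $R_1,R_2$ be connected subgroups of $R$ normalized by $B$.
\begin{enumerate}
\item\label{d1} We have $\tau_a(w|Rw)=J_a(R)$. If $R\cap Q=\{1\}$ and $f$ determines $x$, then $D(R)=J_a(R)$.
\item\label{d2} We have $0\le D(R_1)\le D(R)$.
\item\label{d3} If $\rr=\rr_1+\rr_2$, then $D(R)+D(R_1\cap R_2)\le D(R_1)+D(R_2)$.
\item\label{d4} If $B=A$, then $D(R)$ is the sum of the $D(R\cap U_\beta)$ over all indivisible roots $\beta$.
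\item\label{d5} Let $B=A$. If the weights of $f_1$ over $f$ are $\ge 0$ on a nonempty open set of elements contracting $R$, then $D_a(R;f,f_1)=D_a(R;f)$.
\end{enumerate}
\end{lem}
\begin{proof}
(\ref{d1}) Given $Rw$, the point $w$ is uniformly distributed on $Rw\cap\mathcal D$. Let $v(w)$ be the Haar measure of $\{r\in R:rw\in\mathcal D\}$, and $v'(w)$ that of the subset where $\gamma(a,rw)=\gamma(a,w)$. Both are positive and finite almost everywhere. The information of $\gamma(a,\cdot)$ given $Rw$ is $\log v-\log v'$. Given $Rw\circ a$, it is $\log v\circ a-\log v'-J_a(R)$. The difference is cohomologous to $-J_a(R)$, so $\tau_a(Rw)=-J_a(R)$. Moreover $\tau_a(w)=0$, as $w$ generates an invariant $\sigma$-algebra. Under the additional assumptions, $(Rw,f)$ determines $Rw\cap Qw=\{w\}$, whence $\tau_a(w|Rw,f)=0$.

(\ref{d2}) This follows from Lemma \ref{l_mon} and the identity
\[D(R)-D(R_1)=\tau_a(R_1w|Rw)-\tau_a(R_1w|Rw,f).\]

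(\ref{d3}) The pair $(R_1w,R_2w)$ is equivalent to $(R_1\cap R_2)w$. So we also have
\[D(R_2)-D(R_1\cap R_2)=\tau_a(R_1w|R_2w)-\tau_a(R_1w|R_2w,f).\]
By (\ref{d1}), the first terms on the right of the last two identities are both equal to $J_a(R)-J_a(R_1)$. Since $R_2w$ determines $Rw$, Lemma \ref{l_mon} gives $\tau_a(R_1w|R_2w,f)\le\tau_a(R_1w|Rw,f)$.

(\ref{d4}) Choose an extreme ray of the cone spanned by the weights of $\rr$. Let $\rr_1$ be the sum of the weight spaces on this ray, and $\rr_2$ the sum of the others; both are subalgebras. On some nonempty open subset of $A$, the weights of $\rr_1$ are positive and those of $\rr_2$ are negative. By Corollary \ref{c_indep}, the last inequality in the proof of (\ref{d3}) is then an equality. Thus $D(R)=D(R_1)+D(R_2)$, and we conclude by induction.

(\ref{d5}) Apply Corollary \ref{c_indep} with $f_2=w$ and $f'=(Rw,f)$.
\end{proof}

The last lemma of this section is a form of Ledrappier's invariance principle \cite{Led}.

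\begin{lem}\label{l_inv}
Let $\delta$ be a positive root and let $\delta(a)>0$. If $D_a(U_\delta;x,s)=0$, then $U_\delta$ preserves the splitting.
\end{lem}
\begin{proof}
Write $U=U_\delta$. By \cite[\S 9]{MT} or \cite[\S 7]{EL}, there is a measurable partition $\eta$ of $G/\Gamma$ such that the atom of almost every point is a bounded neighborhood of it in its $U$-orbit, the partitions $a^{-n}\eta$ increase to the partition into points, and $\Ent(a^{-1}\eta|\eta)=J_a(U)$.

Using $c$, let $G$ act on the product $\hat Y$ of $Y$ with the space of splittings of $V$. Transport $\lambda$ to a measure $\hat\lambda$ on the graph of $s$. Lifting the atoms of $\eta$ along $U$-orbits gives a measurable partition $\hat\eta$ of $\hat Y$, with $a^{-n}\hat\eta=\hat\eta\vee a^{-n}\eta$. Both $\hat\eta$ and the partition defined by $(Uw,x,s)$ cut each $U$-orbit into countably many atoms, after removal of a null set. They are therefore commensurate. Since $(w,x,s)$ generates the full $\sigma$-algebra, which has index zero, the hypothesis means that $\tau_a(Uw,x,s)=-J_a(U)$. So for all $n\ge1$,
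\[\Ent(a^{-n}\eta|\hat\eta)=-\tau_{a^n}(\hat\eta)=nJ_a(U)=\Ent(a^{-n}\eta|\eta).\]
Hence $w$ is independent of $\hat\eta$ given $\eta$. In other words, the conditional measures of $\hat\lambda$ on the atoms of $\hat\eta$ are normalized Haar measures. The same then holds for the partitions $a^n\hat\eta$, whose atoms exhaust the $U$-orbits. Thus $\hat\lambda$ is $U$-invariant, which is the assertion.
\end{proof}

\section{Resonance theorem and proofs}

Extending transformations by the identity, we may assume that $M$ is a cube with integral vertices. Put $V=\R^{d+1}$ and $V_0=\R^d\times\{0\}$. Identify $p\in\R^d$ with the ray through $(p,1)$. The group $\SL^\pm(V)$ of matrices with determinant $\pm1$ acts on the sphere of rays, and each piece of an element of $\PC_\proj(M)$ is given by a unique such matrix.

Suppose that $\rho:\Gamma\to\PC_\proj(M)$ is defined over a countable field $K\subset\R$, meaning that the polytopes and matrices describing the generators have coefficients in $K$. Let $\Lambda$ be the group generated by these matrices. Consider the Boolean algebra generated by the $K$-rational hemispheres, modulo nowhere dense sets. Let $X$ be the compact metrizable space of its ultrafilters containing $M$. For $\gamma\in\Gamma$ and $x\in X$, exactly one piece of $\rho(\gamma)$ belongs to $x$; let $c(\gamma,x)$ be its matrix. Then $\gamma x=c(\gamma,x)x$ defines a continuous action on $X$, and $c$ is a locally constant cocycle.

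An ultrafilter $x$ gives a sign to each nonzero $K$-linear form, and is determined by the resulting total order on the space of these forms. The convex subspaces of this order form a finite chain, and by H\"older's theorem the successive quotients embed in $\R$, uniquely up to a positive scalar. Dually, $x$ is described by
\begin{itemize}
\item a flag $L=(0=L_0\subset\dots\subset L_k=V)$ of $K$-rational subspaces, and
\item a ray $x_i$ in each $L_i/L_{i-1}$.
\end{itemize}
The sign of a form is its sign on $x_i$, for the first $i$ such that it does not vanish on $L_i$. This description is Borel and equivariant for $c$. The ray $x_1$ lies in $M$, so that $V=\R x_1\oplus V_0$.

Let $X'\subset X$ be a nonempty closed invariant subset without invariant probability measure, and apply the previous section to it. The variable $L$ takes countably many values. The variable $x$ takes values in a compact manifold of flags equipped with rays. Given $L$, it lies in a product of spheres, of dimension $d+1-k\le d$. We call the weights of $x$ over $L$ the {\it tangent weights}. There are at most $d$ of them, and they are differences of weights of $V$.

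\begin{thm}\label{t_res}
In this situation, the following hold.
\begin{enumerate}
\item\label{r1} Every root outside $Q$ is a positive multiple of a tangent weight.
\item\label{r2} The group $N$ does not preserve the splitting.
\item\label{r3} If $G$ is split, there is no positive root $\alpha$ such that $U_\alpha$ preserves the splitting.
\end{enumerate}
\end{thm}
\begin{proof}
(\ref{r1}) Let $\beta$ be a root that is not a positive multiple of a tangent weight. Choose $b\in\ker\beta$ such that every difference of weights of $V$ vanishing at $b$ lies in $\R\beta$.

The weights of $\xi_b$ are positive near $b$, and those of $\xi_{b^{-1}}$ are positive near $b^{-1}$. Both neighborhoods meet the open half-space $\{\beta<0\}$. Together, these two flags determine the decomposition of $V$ according to the exponents of $b$. This decomposition passes to each $L_i/L_{i-1}$, and $x_i$ lies in one summand, whose exponent is constant by ergodicity. Taking for $\Sigma$ the product of the spheres of these summands, we see that the weights of $x$ over $(\xi_b,\xi_{b^{-1}},L)$ are the tangent weights vanishing at $b$. They lie in $\R_{\le 0}\beta$, so they are $\ge 0$ on $\{\beta<0\}$.

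Let $\beta(a)>0$. Start from the constant variable, whose defect is zero, and add $\xi_b$, $\xi_{b^{-1}}$, $L$ and $x$ in turn. By Lemma \ref{l_def}(\ref{d5}), and because $L$ is countably valued, the defect does not change:
\[D_a(U_\beta;\xi_b,\xi_{b^{-1}},L,x)=0.\]
By Lemma \ref{l_def}(\ref{d1}), $\beta$ is not outside $Q$.

\smallskip
Both (\ref{r2}) and (\ref{r3}) follow from the next claim. {\it Let $\alpha$ be a positive root such that $U_\alpha$ preserves the splitting. Let $\beta$ be a root, not proportional to $\alpha$, such that $\delta=\alpha+\beta$ is a root. Let $U$ be the subgroup with Lie algebra $[\g_\alpha,\g_\beta]\oplus\g_{2\delta}$. If $\alpha(a)=0$ and $\beta(a)>0$, then}
\begin{equation}\label{e_claim}
D_a(U;x,s)=D_a(U_{2\delta};x,s).
\end{equation}

To prove it, choose $b\in A$ separating the weights of $V$, with $\beta(b)<0<\delta(b)$, and put $\xi=\xi_b$. Put $B=\ker\alpha$ and
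\[\mathfrak e=\bigoplus_{j\ge 0}\g_{\beta+j\alpha},\qquad \mathfrak z=\bigoplus_{i\ge 2,\;j\ge 0}\g_{i\beta+j\alpha}.\]
The group $B$ acts on $\mathfrak e$ by scalars. So for every subspace $E\subset\mathfrak e$, the subgroup $R_E=\exp(E\oplus\mathfrak z)$ is normalized by $B$ and expanded by $a$. Define
\[\Delta(E)=D_a(R_E;\xi)-D_a(R_{\{0\}};\xi).\]
By Lemma \ref{l_def}(\ref{d2}) and (\ref{d3}), the function $\Delta$ is nonnegative and nondecreasing, and $\Delta(E+E')\le\Delta(E)+\Delta(E')$.

Next, $\Delta$ is invariant under $\Ad(U_\alpha)$. Indeed, let $u\in U_\alpha$ and $E'=\Ad(u^{-1})E$, so that $R_Eu=uR_{E'}$. We have $\xi\circ u=c(u,\cdot)\xi$, since $u$ preserves the splitting. Hence $(R_Ew,\xi)\circ u$ and $(R_{E'}w,\xi)$ determine each other given $\kappa_u$. As $u$ preserves $\lambda$ and commutes with $a$, Lemma \ref{l_ind} gives $\tau_a(R_Ew,\xi)=\tau_a(R_{E'}w,\xi)$. Since also $J_a(R_E)=J_a(R_{E'})$, we get $\Delta(E)=\Delta(E')$.

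By Lemma \ref{l_def}(\ref{d4}), $\Delta(\g_\beta)=D_a(U_\beta;\xi)-D_a(U_{2\beta};\xi)$. Both terms vanish by Lemma \ref{l_def}(\ref{d5}), applied near $b$. It follows that $\Delta$ vanishes on the span of $\Ad(U_\alpha)\g_\beta$, and hence on its subspace $[\g_\alpha,\g_\beta]$. By Lemma \ref{l_def}(\ref{d4}) again, this says that $D_a(U;\xi)=D_a(U_{2\delta};\xi)$.

Finally add $\xi_{b^{-1}}$, $L$ and $x$ in turn to the variable $\xi$. The weights of $\xi_{b^{-1}}$ are positive near $b^{-1}$, where $\delta<0$. The pair $(\xi,\xi_{b^{-1}})$ is equivalent to $s$, and as in (\ref{r1}) the weights of $x$ over $(s,L)$ are zero. So neither defect changes, and (\ref{e_claim}) is proved.

\smallskip
(\ref{r2}) Let $-\delta$ be the simple root such that $\delta$ is outside $Q$. Since $G$ is simple of rank $\ge 2$, there is a simple root $\alpha$ adjacent to $-\delta$. Then $\beta=\delta-\alpha$ is a root and $[\g_\alpha,\g_\beta]\ne 0$. Suppose that $U_\alpha$ preserves the splitting. Since $U\cap Q=\{1\}$, Lemma \ref{l_def}(\ref{d1}) turns (\ref{e_claim}) into $J_a(U)=J_a(U_{2\delta})$. This is false, as $\delta(a)>0$.

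\smallskip
(\ref{r3}) If $G$ is split, (\ref{e_claim}) reads $D_a(U_\delta;x,s)=0$. By Lemma \ref{l_inv}, if $U_\alpha$ preserves the splitting and a positive root $\delta$ differs from $\alpha$ by a root, then $U_\delta$ preserves it too. Every positive root is joined to the highest root by a chain of such steps. So if one $U_\alpha$ preserved the splitting, then $N$ would, contrary to (\ref{r2}).
\end{proof}

It remains to produce the set $X'$. For an algebraic $\Q$-subgroup $H$ of $\SL^\pm_{d+1}$, let $\PC_H(M)$ be the group of transformations all of whose matrices lie in $H(\R)$. Let $\h_\C$ be the Lie algebra of $H(\C)$.

\begin{prop}\label{p_red}
Suppose that the real Lie algebra $\g$ does not embed in $\h_\C$, and that some homomorphism $\Gamma\to\PC_H(M)$ has infinite image. Then there is such a homomorphism $\rho$, defined over a real number field, for which $X$ contains a nonempty closed invariant subset $X'$ without invariant probability measure. Moreover, $\rho(\Gamma)$ does not preserve the Lebesgue measure.
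\end{prop}
\begin{proof}
By Margulis' superrigidity theorem \cite[IX.6.15]{Mar}, the assumption on $\g$ implies:
\begin{itemize}
\item[$(*)$] every homomorphism from a finite index subgroup of $\Gamma$ to $H(\C)$ has finite image.
\end{itemize}
Let $\Gamma_m$ be the intersection of the subgroups of index $\le m$ in $\Gamma$. It is normal, of finite index, and finitely generated.

\smallskip
{\it Reduction to a number field.} Let $\rho$ have infinite image. Assume by contradiction that all homomorphisms $\Gamma\to\PC_H(M)$ defined over a number field have finite image.

Fix a finite symmetric generating set $S$ of $\Gamma$, and a finite set of defining relators including the words $\sigma\sigma^{-1}$ for $\sigma\in S$. Each $\rho(\sigma)$ is described by open polytopes $M_{\sigma,j}$ and matrices $h_{\sigma,j}$; these matrices generate a group $\Lambda$. An {\it itinerary} of a word in $S$ is a sequence of pieces visited by some point when the letters are applied in turn. Its {\it product} is the product of the corresponding matrices. A word is trivial under $\rho$ if and only if all its itineraries have product $1$.

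Fix $m$, and a word representing some $\gamma_0\in\Gamma_m$ with $\rho(\gamma_0)\ne 1$. Let $t$ be the tuple of coefficients of the polytopes and matrices. Consider the following conditions on a tuple $t'$ of the same length:
\begin{itemize}
\item $t'$ satisfies all polynomial equations over $\Q$ satisfied by $t$;
\item for each $\sigma$, the polytopes given by $t'$ are disjoint, have dense union in $M$, and are mapped into $M$ by their matrices;
\item each relator has the same itineraries for $t'$ as for $t$;
\item the word $\gamma_0$ has an itinerary for $t'$ whose product is not $1$.
\end{itemize}
They define a semialgebraic set over $\Q$ containing $t$. This set therefore has a point $t'$ with real algebraic coordinates. The point $t'$ defines a homomorphism $\rho':\Gamma\to\PC_H(M)$ with $\rho'(\gamma_0)\neq 1$, and a specialization homomorphism $\varphi$ from $\Lambda$ onto the group $\Lambda'$ generated by the new matrices. By assumption $\rho'$ has finite image.

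Let $M'$ be the set of points of $M$ lying on no $\Lambda'$-translate of a hyperplane bounding one of the new polytopes. It is dense, and $\Gamma$ acts on it through $\rho'$. For $p\in M'$ in the $j$-th piece of $\rho'(\sigma)$, let $\tilde c(\sigma,p)$ be the {\it old} matrix $h_{\sigma,j}$. By the third condition, this extends to a cocycle $\tilde c:\Gamma\times M'\to\Lambda$. It satisfies $\gamma p=\varphi(\tilde c(\gamma,p))p$.

Choose $p\in M'$ moved by $\gamma_0$. Its orbit is finite and has more than $m$ elements. On the stabilizer of $p$, the map $\tilde c(\cdot,p)$ is a homomorphism, and by $(*)$ its kernel $\Gamma'$ has finite index in $\Gamma$. The map $\gamma\Gamma'\mapsto\tilde c(\gamma,p)$ is well defined and injective. It is $1$-Lipschitz from the Schreier graph of $\Gamma/\Gamma'$ to the Cayley graph of $\Lambda$.

As $m$ varies, these Schreier graphs have unbounded size, so they form a family of expanders by Property~T. The group $\Lambda$ does not depend on $m$. Being a finitely generated linear group, it embeds coarsely in a Hilbert space \cite{GHW}. The Poincar\'e inequality for expanders then forces half of the vertices of each graph into a ball of fixed radius in $\Lambda$. This contradicts injectivity.

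\smallskip
{\it Construction of $X'$.} Now let $\rho$ have infinite image and be defined over a number field $K$. Let $X_m$ be the set of $x\in X$ such that $c(\gamma,x)\ne 1$ for some $\gamma\in\Gamma_m$. It suffices to test generators of $\Gamma_m$, so $X_m$ is clopen. It is invariant since $\Gamma_m$ is normal, and nonempty since $\rho(\Gamma_m)\ne\{1\}$. So $X'=\bigcap_mX_m$ is nonempty. It contains no finite orbit, by $(*)$ applied to the restriction of $c(\cdot,x)$ to the stabilizer of $x$.

Suppose that $X'$ carries an invariant probability measure $\nu$, which we can take ergodic. By Stuck and Zimmer \cite[Corollary 4.4]{SZ}, an ergodic probability-preserving action of $\Gamma$ without finite orbits is essentially free. Since $\gamma x=c(\gamma,x)x$, the map $c(\cdot,x)$ is injective for almost every $x$.

On the other hand, $\Lambda$ is discrete in $\prod_vH(K_v)$, where $v$ ranges over some finite set of places of $K$. By the cocycle superrigidity theorem, in the form of Fisher and Margulis \cite[Theorem 1.4]{FM}, the cocycle $c$ is cohomologous in $H(K_v)$ to the product of a continuous homomorphism, defined on a finite cover of $G$, with a cocycle valued in a compact subgroup. The homomorphism is trivial: by connectedness if $v$ is finite, and by the assumption on $\g$ otherwise. Hence there is a finite subset $F\subset\Lambda$ such that $\nu\{x:c(\gamma,x)\in F\}\ge 1/2$ for all $\gamma\in\Gamma$. But by injectivity the sum of these numbers is at most $|F|$. This is a contradiction.

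Finally, suppose that $\rho(\Gamma)$ preserves the Lebesgue measure. This gives an invariant finite measure on $X$, of full support. Its normalized restrictions to the sets $X_m$ accumulate on an invariant probability measure on $X'$, which we have just excluded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_gen}]
In each case we check that $\g$ does not embed in $\h_\C$, and show that the conclusion of Proposition \ref{p_red} is impossible.

(\ref{g1}) First observe that $n(G)\ge r(G)+1$. Indeed, let $\omega\neq0$ be the highest restricted weight of a nontrivial irreducible representation. The negative roots not orthogonal to $\omega$ are those outside some proper parabolic subgroup, and reflecting $\omega$ in them produces at least $r(G)$ further weights. So for $d<r(G)$ we can take $H=\SL^\pm_{d+1}$. Theorem \ref{t_res}(\ref{r1}) gives at least $r(G)$ tangent weights, while there are at most $d$.

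(\ref{g2}) Let $H$ be the stabilizer of $V_0$, so that $\PC_H(M)=\PC_\aff(M)$. For $d<n(G)$, every homomorphism $\g\to\h_\C$ acts trivially on $V_0\otimes\C$, and hence is zero. The same then holds for the subgroup of $H$ acting trivially on $V/V_0$, which corresponds to volume-preserving affine maps. For this subgroup, the last assertion of Proposition \ref{p_red} is absurd.

(\ref{g3}) Let $H$ be the solvable group stabilizing each of the $d$ coordinate lines of $V_0$. These lines, together with $\R x_1$, decompose $V$ into $d+1$ fields of lines on $Y$ that are equivariant under all of $G$. By ergodicity, each $V_\chi$ is the sum of a fixed subfamily of them. So $N$ preserves the splitting, contrary to Theorem \ref{t_res}(\ref{r2}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_sl}]
Here $r(G)=n-1$ and $n(G)=n$, so (\ref{sl1}) is a case of Theorem \ref{t_gen}(\ref{g1}). For (\ref{sl2}) it remains to exclude $d=n-1$. As above, Proposition \ref{p_red} applies to the stabilizer $H$ of $V_0$.

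By Theorem \ref{t_res}(\ref{r1}), there are exactly $d$ roots $\beta_1,\dots,\beta_d$ outside $Q$, the flag $L$ is trivial, and the tangent weights are $t_1\beta_1,\dots,t_d\beta_d$ for some $t_i>0$. The decomposition $V=\R x_1\oplus V_0$ is equivariant under $G$. If $\chi_0$ is the weight of $\R x_1$, the weights of $V_0$ are therefore the $\chi_0+t_i\beta_i$.

There is a positive root $\alpha$ such that the $t_i\beta_i$ are pairwise distinct modulo $\R\alpha$:
\begin{itemize}
\item For $\SL_n(\R)$, the group $Q$ is the stabilizer of a line or of a hyperplane. The $\beta_i$ are linearly independent, and we take $\alpha=-\beta_1$.
\item For $\Sp_n(\R)$ with $Q$ the stabilizer of a line, the $\beta_i$ are $-2e_1$ and $-e_1\pm e_j$ for $j\ge 2$. We take $\alpha=2e_1$.
\item The only other case is $\Sp_4(\R)$ with $Q$ the stabilizer of a Lagrangian plane. The $\beta_i$ are $-2e_1$, $-e_1-e_2$ and $-2e_2$, and we take $\alpha=e_1+e_2$.
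\end{itemize}
By Lemma \ref{l_tri}, $U_\alpha$ preserves each weight space of $V_0$. It also preserves $\R x_1$. So it preserves the splitting, contrary to Theorem \ref{t_res}(\ref{r3}).
\end{proof}

For non-split $G$, the number $r(G)$ is in general smaller than the bound in Zimmer's conjecture, and we do not obtain that bound. The results above suggest a stronger statement, which we leave open: if some homomorphism $\Gamma\to\PC_H(M)$ has infinite image, does some finite index subgroup of $\Gamma$ have a homomorphism to $H(\R)$ with infinite image?

\begin{thebibliography}{BFH2}

\bibitem[BV]{BV} M. Bridson, K. Vogtmann. Actions of automorphism groups of free groups on homology spheres and acyclic manifolds. Comment. Math. Helv. 86 (2011).

\bibitem[Bri]{Bri} M. Brin. Higher dimensional Thompson groups. Geom. Dedicata 108 (2004).

\bibitem[BDZ]{BDZ} A. Brown, D. Damjanovi\'c, Z. Zhang. $C^1$ actions on manifolds by lattices in Lie groups. Compos. Math. 158 (2022).

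\bibitem[BFH1]{BFH1} A. Brown, D. Fisher, S. Hurtado. Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T). Ann. of Math. 196 (2022).

\bibitem[BFH2]{BFH2} A. Brown, D. Fisher, S. Hurtado. Zimmer's conjecture for non-uniform lattices: escape of mass and growth of cocycles. arXiv:2105.14541.

\bibitem[BRW]{BRW} A. Brown, F. Rodriguez Hertz, Z. Wang. Invariant measures and measurable projective factors for actions of higher-rank lattices on manifolds. Ann. of Math. 196 (2022).

\bibitem[BS]{BS} R. Butler, K. Schmidt. An information cocycle for groups of non-singular transformations. Z. Wahrsch. Verw. Gebiete 69 (1985).

\bibitem[C1]{C1} Y. Cornulier. Property FW and 1-dimensional piecewise groups. arXiv:2003.11389.

\bibitem[C2]{C2} Y. Cornulier. Commensurating actions for groups of piecewise continuous transformations. Ann. H. Lebesgue 4 (2021).

\bibitem[DH]{DH} B. Deroin, S. Hurtado. Non left-orderability of lattices in higher rank semi-simple Lie groups. arXiv:2008.10687.

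\bibitem[EK]{EK} M. Einsiedler, A. Katok. Invariant measures on $G/\Gamma$ for split simple Lie groups. Comm. Pure Appl. Math. 56 (2003).

\bibitem[EL]{EL} M. Einsiedler, E. Lindenstrauss. Diagonal actions on locally homogeneous spaces. In: Homogeneous flows, moduli spaces and arithmetic, Clay Math. Proc. 10, 2010.

\bibitem[FH]{FH} D.-J. Feng, H. Hu. Dimension theory of iterated function systems. Comm. Pure Appl. Math. 62 (2009).

\bibitem[FM]{FM} D. Fisher, G. Margulis. Local rigidity for cocycles. Surv. Differ. Geom. 8 (2003).

\bibitem[GHW]{GHW} E. Guentner, N. Higson, S. Weinberger. The Novikov conjecture for linear groups. Publ. Math. IH\'ES 101 (2005).

\bibitem[Led]{Led} F. Ledrappier. Positivity of the exponent for stationary sequences of matrices. In: Lyapunov exponents, Lecture Notes in Math. 1186, Springer, 1986.

\bibitem[LL]{LL} F. Ledrappier, P. Lessa. Exact dimension of Furstenberg measures. Geom. Funct. Anal. 33 (2023).

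\bibitem[LMT]{LMT} Y. Lodha, N. Matte Bon, M. Triestino. Property FW, differentiable structures, and smoothability of singular actions. J. Topol. 13 (2020).

\bibitem[Mar]{Mar} G. Margulis. Discrete subgroups of semisimple Lie groups. Springer, 1991.

\bibitem[MT]{MT} G. Margulis, G. Tomanov. Invariant measures for actions of unipotent groups over local fields on homogeneous spaces. Invent. Math. 116 (1994).

\bibitem[NZ]{NZ} A. Nevo, R. Zimmer. A structure theorem for actions of semisimple Lie groups. Ann. of Math. 156 (2002).

\bibitem[SS]{SS} R. Sauer, E. Schesler. Higher Brin--Thompson groups are Kazhdan. With an appendix by F. Fournier-Facio. arXiv:2610.09524.

\bibitem[Sha]{Sha} Y. Shalom. Rigidity of commensurators and irreducible lattices. Invent. Math. 141 (2000).

\bibitem[SZ]{SZ} G. Stuck, R. Zimmer. Stabilizers for ergodic actions of higher rank semisimple groups. Ann. of Math. 139 (1994).

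\bibitem[Ye]{Ye} S. Ye. Piecewise linear actions and Zimmer's program. arXiv:1301.6366.

\bibitem[Zim]{Zim} R. Zimmer. Ergodic theory and semisimple groups. Birkh\"auser, 1984.

\end{thebibliography}
\end{document}
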